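\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27truemm]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Rec}{Rec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\pr}{pr}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\title[Galois module structure of minus class groups]{Galois module structure of minus class groups from Stickelberger elements}
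\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{class groups, Galois module structure, CM-fields, Stickelberger elements}
\subjclass[2020]{11R29, 11R33, 11R42}

\begin{document}

\begin{abstract}
Let $K/k$ be a finite Galois CM-extension and $p$ an odd prime number with $\mu_p\not\subset K$.
We determine the isomorphism class of the minus part of the $p$-class group of $K$, as a Galois module, from values of abelian $L$-functions at $s=0$.
The Galois group and the ramification are arbitrary.
In the abelian case, we realize this module as the row span of a matrix of logarithmic derivatives of Stickelberger elements, and we determine its annihilator.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

A basic problem on special values of $L$-functions is to find out how much they know about class groups.
We study it for a finite Galois extension $K/k$, where $k$ is totally real and $K$ is a CM-field.
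We fix an odd prime number $p$ and put $G=\Gal(K/k)$.
Our object is the $\Z_p[G]$-module $(\Cl_K\otimes\Z_p)^-$.

If $G$ is abelian of order prime to $p$, then finite $\Z_p[G]$-modules are classified by their higher Fitting ideals.
In that situation, Kolyvagin \cite{Kol} and Rubin \cite{Rub} for $k=\Q$, and Kurihara \cite{Kur03} for general $k$ under some hypotheses, determined the structure of the class group from Stickelberger elements.

If $p$ divides $\#G$, the known results concern coarser invariants.
For abelian $G$, Dasgupta--Kakde \cite{DK} proved Kurihara's formula for the Fitting ideal of the Pontryagin dual of the minus $T$-ray class group.
Atsuta--Kataoka \cite{AK} computed the Fitting ideal without the dual, assuming the minus part of the equivariant Tamagawa number conjecture (eTNC), which is now a theorem \cite{BBDS}, \cite{DKS}.
Higher Fitting ideals are studied in \cite{Kur12}, \cite{BKS} and \cite{PY}, but they no longer classify modules.
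Greither--Kataoka describe the class group up to an equivalence which disregards cohomologically trivial modules, and they set the isomorphism class aside as too ambitious (see \cite[\S 1]{GKa}).

In this paper we determine {\it the isomorphism class itself}.
We allow $p$ to divide $\#G$, the inertia groups to be non-cyclic, and $G$ to be non-abelian, and we assume no conjecture.
As in Kolyvagin's theorem, the analytic input consists of Stickelberger elements of auxiliary tamely ramified extensions.
We do not treat $p=2$, and we need the condition on roots of unity in (A) or (B) below.

\subsection{Logarithmic derivatives of Stickelberger elements}\label{Intro1}

Let $j\in G$ be the complex conjugation and put $\Z_p[G]^-=\Z_p[G]/(1+j)$.
We work in one of the following two cases.
\begin{itemize}
\item[(A)]
$G$ is abelian, and $R=\Z_p[G]^{\chi}$ is the local factor of $\Z_p[G]^-$ attached to an odd character $\chi$ of the prime-to-$p$ part of $G$.
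We assume that $\mu_p(K)^{\chi}=0$ or that $k=\Q$.
We put $k_0=k$.
\item[(B)]
$G$ is arbitrary, $\mu_p\not\subset K$, and $R=\Z_p[G]^-$.
We put $k_0=K^+$.
\end{itemize}
In both cases we regard $R$ as a direct factor of $\Z_p[G]$ and put
\[
E=R[1/p],\qquad X=R\otimes_{\Z[G]}\Cl_K .
\]

For $n\geq1$, put $K_n=K(\mu_{p^n})$ and fix a generator $\zeta$ of $\mu_{p^n}$.
Let $V_n$ be the group of elements of $k_0^{\times}$ all of whose valuations are divisible by $p^n$.
Let $\PP_n$ be the set of primes $w$ of $K_n$ which are unramified and of degree one over $\Q$ and which split completely in $K_n(V_n^{1/p^n})$.
We also write $w$ for the prime of $K$ below it, and we define $\log_w:\OO_{K_w}^{\times}\to\Z/p^n$ by
\[
u^{(Nw-1)/p^n}\equiv\zeta^{\log_w(u)}\pmod w .
\]
For $g\in G$, the conjugate prime $gw$ of $K$ is equipped with $\log_{gw}=\log_w\circ g^{-1}$.
The members of a tuple of primes are always assumed to lie above distinct primes of $k$.

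Let $k\subset k'\subset k_0$ be such that $H=\Gal(K/k')$ is abelian.
Let $Q=\{w_1,\dots,w_r\}$ consist of primes as above, with $r\leq 3$, and let $v_i$ be the prime of $k'$ below $w_i$.
We choose characters $\lambda_i:\Gal(k'^{\,\mathrm{ab}}/k')\to\Z/p^n$, unramified outside $v_i$, such that $\lambda_i\circ\rec_{w_i}=\log_{w_i}$ on units (see Lemma \ref{lem:char}).
Here $\rec_{w_i}$ is the reciprocity map of $K_{w_i}=k'_{v_i}$, which sends uniformizers to arithmetic Frobenius elements.

Let $K_Q$ be the composite of $K$ and the fields cut out by the $\lambda_i$.
Then $\Gal(K_Q/k')=H\times\Gamma$ with $\Gamma=(\Z/p^n)^r$.
We consider the Stickelberger element
\[
\theta_Q=\sum_{\xi}L_Q(0,\xi)\,e_{\xi^{-1}}=\sum_{\gamma\in\Gamma}\theta_{Q,\gamma}\,\gamma,
\qquad \theta_{Q,\gamma}\in\Q_p[H]^- .
\]
Here $\xi$ runs over the odd characters of $H\times\Gamma$, $e_{\xi}$ is the usual idempotent, and $L_Q$ is the primitive $L$-function with the Euler factors at $v_1,\dots,v_r$ removed.
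The element $\theta_{\emptyset}$ is invertible in $\Q_p[H]^-$.
Lifting the values of the $\lambda_i$ to integers, we put
\[
d_Q=\theta_{\emptyset}^{-1}\sum_{\gamma\in\Gamma}\theta_{Q,\gamma}\,\lambda_1(\gamma)\cdots\lambda_r(\gamma),
\qquad f_{il}=\lambda_l(\Frob_{v_i})\quad(i\neq l).
\]
We abbreviate $d_{\{w_1,w_2\}}$ to $d_{12}$, and so on.

\begin{defn}\label{defn:der}
The logarithmic derivatives for $K/k'$ are the elements
\begin{align*}
\partial(w_1)&=d_1,\\
\partial(w_1,w_2)&=d_1d_2-d_{12}+f_{12}f_{21},\\
\partial(w_1,w_2,w_3)&=d_{123}-d_1d_{23}-d_2d_{13}-d_3d_{12}+2d_1d_2d_3\\
&\qquad-f_{12}f_{23}f_{31}-f_{13}f_{32}f_{21}
\end{align*}
of $\Q_p[H]^-$.
In case (A) we have $k'=k$, and we project them to $E$.
\end{defn}

We write $\approx$ for a congruence modulo $p^{n-c}$, where $c$ is a constant depending only on $K/k$ and $p$.
We will see in \S\ref{sec:Stick} that the above elements have bounded denominators and that, up to $\approx$, they are independent of the lifts.
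Their definition makes no use of the module $X$.

\begin{eg}
Let $k'=\Q$, let $\psi$ be an odd character of $H$, and let $m$ be the product of its conductor and the primes $v_i$. Then
\[
\psi(d_Q)\approx\frac{(-1)^r}{B_{1,\psi^{-1}}}\sum_{\substack{1\leq a\leq m\\ (a,m)=1}}\frac{a}{m}\,\psi(a)^{-1}\lambda_1(a)\cdots\lambda_r(a),
\]
where $\lambda_i$ is a discrete logarithm modulo $v_i$.
\end{eg}

Densities and mean values on $\PP_n$ refer to the ordering by norm.
For tuples they are iterated: we average over the last prime first, then over the preceding one, and so on.

\subsection{Description of the class group}\label{Intro2}

The first main theorem writes down the class group in the abelian case.

\begin{thm}\label{thm1}
Suppose that we are in case (A) and that $n$ is sufficiently large.
Fix $w_0\in\PP_n$ which splits completely in the maximal abelian extension of $K_n$ of exponent $p^n$ unramified outside $p$.
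Take $w_1,\dots,w_s,w_1',\dots,w_s'\in\PP_n$ such that each $w'_l$ has trivial class in $X$.
Let $M\subset(E/R)^{s}$ be the $R$-module generated by the rows of the matrix
\[
\bigl(\partial(w_0,w_i,w'_l)\bmod R\bigr)_{1\leq i,l\leq s}.
\]
Then $M$ is isomorphic to a subquotient of $X$.
Moreover, we have
\[
X\simeq M
\]
for a set of such tuples whose relative density tends to $1$ as $s\to\infty$.
\end{thm}

The first derivatives already give the exact annihilator.
Let $\tau:E/R\to\Q_p/\Z_p\subset\Q/\Z$ be the coefficient of the identity element of $G$.

\begin{thm}\label{thm2}
Suppose that we are in case (A) and that $n$ is sufficiently large. Then
\[
\Ann_R(X)=\{a\in R\mid a\,\partial(w)\in R\text{ for all }w\in\PP_n\}.
\]
More precisely, for every $a\in R$, the mean value of $\exp\bigl(2\pi\sqrt{-1}\,\tau(a\,\partial(w))\bigr)$ over $w\in\PP_n$ is $\#\{x\in X\mid ax=0\}/\#X$.
\end{thm}

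\subsection{A complete analytic invariant}\label{Intro3}

The choice of primes in Theorem \ref{thm1} refers to the class group.
We now remove this reference and also include non-abelian extensions.

For $\mathbf{w}=(w_1,\dots,w_r)\in\PP_n^r$ with any $r\geq2$, we define a vector $\partial[\mathbf{w}]$.
In case (A), it consists of all $\partial(w_i,w_l)$ and all $\partial(w_i,w_l,w_m)$.
In case (B), it consists of the same derivatives for all tuples $(g_1w_1,\dots,g_rw_r)$ with $g_i\in G$ and all abelian extensions $K/K^H$ with $H=\langle j,h\rangle$, $h\in G$.

\begin{defn}\label{defn:model}
Let $M$ be a finite $R$-module and put $M^*=\Hom_R(M,E/R)$.
An {\it $M$-matrix} of size $r$ is a family $A=(a_{il})_{1\leq i\neq l\leq r}$ in $E$ such that
\[
a_{il}\equiv y_l(x_i)\pmod R
\]
for some $x_i\in M$ and $y_i\in M^*$.
A {\it random} $M$-matrix is obtained by choosing the $x_i$ and $y_i$ independently and uniformly, and then the $a_{il}$ independently by the Haar measures of their cosets.
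In case (A) we put
\[
\cyc(A)=\Bigl((a_{il}a_{li})_{i<l},\ (a_{il}a_{lm}a_{mi}+a_{im}a_{ml}a_{li})_{i<l<m}\Bigr).
\]
In case (B), $\cyc(A)$ consists of the same expressions for the families $(\pr_H(g_ia_{il}g_l^{-1}))$, with $H$ and $g_i$ as above.
Here $\pr_H:\Q_p[G]^-\to\Q_p[H]^-$ deletes the terms outside $H$.
We write $\nu_r(M)$ for the distribution of $\cyc(A)$, where $A$ is a random $M$-matrix.
\end{defn}

\begin{thm}\label{thm3}
In both cases, the vectors $\partial[\mathbf{w}]$ have a limit distribution $\nu_r^{\mathrm{an}}$, and
\[
\nu_r^{\mathrm{an}}=\nu_r(X).
\]
That is, if $U$ is compact and open and $n$ is sufficiently large, then the tuples $\mathbf{w}\in\PP_n^r$ with $\partial[\mathbf{w}]\in U$ have density $\nu_r(X)(U)$.
\end{thm}

The following is the central result of this paper.
For abelian $G$, we let $G$ act on the Pontryagin dual $M^{\vee}$ by $(gf)(x)=f(gx)$, so that $M^{\vee}\simeq M^*$.

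\begin{thm}\label{thm4}
For a finite $R$-module $M$, the following are equivalent.
\begin{itemize}
\item[(i)] We have $\nu_r^{\mathrm{an}}=\nu_r(M)$ for every $r$.
\item[(ii)] In case (A), we have $M\simeq X$ or $M\simeq X^{\vee}$. In case (B), we have $M\simeq X$.
\end{itemize}
\end{thm}

Thus, in case (B), two CM-extensions with group $G$ have the same limit distributions if and only if their modules $X$ are isomorphic.
In case (A), the derivatives over $k$ determine exactly the unordered pair $\{X,X^{\vee}\}$.
These two modules can have different Fitting ideals (see \cite{GKu}, \cite{AK}), so the ambiguity is real.
If $\mu_p\not\subset K$, case (B) removes it by using the intermediate fields.
One suitable tuple of primes suffices to certify the structure (see Remark \ref{rem:finite}).

We outline the proofs.
In \S\ref{sec:link} we define linking numbers of primes with values in $E$.
Their denominators record the ideal classes, and their integral parts are equidistributed.
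In \S\ref{sec:Stick} we show that the logarithmic derivatives are cyclic sums of linking numbers, and we deduce Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}.
As we allow a bounded loss of precision, this step can be done one character at a time, which is why ramification causes no difficulty.
In \S\ref{sec:alg} we recover a module from cyclic sums.
Over a field, they determine a generic matrix up to transposition and diagonal conjugation.
The main point is to prove that these operations are integral, and this is done by a counting argument.

The interpretation of Kolyvagin derivatives of Stickelberger elements as minors goes back to Kurihara \cite{Kur12}, and the language of linking numbers comes from arithmetic topology \cite{Mor}.
Lemma \ref{lem:tri} is a variant of Loewy's theorem on matrices with equal principal minors \cite{Loe}.

\section{Linking numbers and their distribution}\label{sec:link}

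\subsection{Definition of linking numbers}

We first justify the choice made in \S\ref{Intro1}.

\begin{lem}\label{lem:char}
The characters $\lambda_i$ exist.
\end{lem}

\begin{proof}
Let $C$ be the ray class group of $k'$ modulo $v_i$.
The kernel of $\OO_{K_{w_i}}^{\times}/p^n\to C/p^n$ is the image of the group of elements of $k'^{\times}$ whose valuations are divisible by $p^n$.
This group lies in $V_n$, which is $G$-stable, so it consists of $p^n$-th powers in $K_{w_i}$.
Hence the map is injective, and $\log_{w_i}$ extends to $C/p^n$ because $\Z/p^n$ is self-injective.
\end{proof}

Let $\mathcal{D}$ be the minus part of the free $\Z_p$-module on the finite primes of $K$.
A prime $w$ is identified with $\frac{1-j}{2}w\in\mathcal{D}$.
We have an exact sequence
\[
0\to\mu_{p^{\infty}}(K)\to(K^{\times}\otimes\Z_p)^-\to\mathcal{D}\to(\Cl_K\otimes\Z_p)^-\to0 .
\]
Fix a power $q$ of $p$ which kills both end terms.
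We assume $q^3\mid p^n$ and put $q_n=p^n/q^2$.
For $D\in\mathcal{D}$, choose $\beta_D\in(K^{\times}\otimes\Z_p)^-$ with divisor $qD$.
We also choose an extension of $\log_w$ to a homomorphism on $K_w^{\times}$.

\begin{defn}
We define
\begin{equation}\label{eq:lk}
\lk(D,w)=\frac1q\sum_{g\in G}\log_w(g\beta_D)\,g^{-1}\in\Q_p[G]^-/q_n\Z_p[G]^- ,
\end{equation}
and we use the same symbol for its image in $E/q_nR$.
\end{defn}

This is independent of $\beta_D$, since $\log_w$ maps $\mu_{p^\infty}(K)$ to multiples of $p^n/q$.
It is $\Z_p[G]$-linear in $D$.
If $D$ is prime to the conjugates of $w$, it does not depend on the extension of $\log_w$.
If $D$ is the divisor of $u$, then
\begin{equation}\label{eq:principal}
\lk(D,w)=\sum_{g\in G}\log_w(gu)\,g^{-1}
\end{equation}
is integral.
Therefore $\lk(-,w)$ induces an element $y_w\in X^*$, which does not depend on the extension.
Writing $x_w\in X$ for the class of $w$, we have
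\begin{equation}\label{eq:polar}
\lk(w',w)\equiv y_w(x_{w'})\pmod R,
\end{equation}
where $w'=w$ is allowed.

\subsection{Equidistribution}

\begin{prop}\label{prop:cheb}
Fix $w_1,\dots,w_s\in\PP_n$ with $s\geq0$, and put
\begin{align*}
\mathcal{X}&=\{(x,(a_i))\in X\times(E/q_nR)^s\mid a_i\equiv y_{w_i}(x)\bmod R\},\\
\mathcal{Y}&=\{(y,(b_i))\in X^*\times(E/q_nR)^s\mid b_i\equiv y(x_{w_i})\bmod R\}.
\end{align*}
As $w$ runs over $\PP_n$, the pair formed by $(x_w,(\lk(w,w_i))_i)$ and $(y_w,(\lk(w_i,w))_i)$ is equidistributed in $\mathcal{X}\times\mathcal{Y}$.
\end{prop}

\begin{proof}
We describe both components by Frobenius elements.

Let $\mathfrak{m}$ be the product of the conjugates of the $w_i$.
The map $D\mapsto([D],(\lk(D,w_i))_i)$, defined on ideals prime to $\mathfrak{m}$, takes values in $\mathcal{X}$.
By \eqref{eq:principal} and the Chinese remainder theorem, it is surjective and factors through the ray class group modulo $\mathfrak{m}$.
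Hence there is an abelian extension $F_1/K$, Galois over $k$, with $\Gal(F_1/K)\simeq\mathcal{X}$ as $G$-modules.
The first component is the Frobenius of $w$ in $F_1$.

Next choose a finite $G$-stable set $\Sigma$ of primes of $K$ which are split over $k$, contain the $w_i$, and generate $\Cl_K$.
Let $W$ be the $R$-component of $\OO_{K,\Sigma}^{\times}\otimes\Z_p$.
Let $\Lambda$ be the $R$-component of the module of divisors supported on $\Sigma$.
It is $R$-free with a basis containing the $w_i$, and the cokernel of $W\to\Lambda$ is $X$.
Put $F_2=K_n(W^{1/p^n})$.
As $p$ is odd, we have $H^1(\Gal(K_n/K),\mu_{p^n})=0$, so $W/p^n$ injects into $K_n^{\times}/p^n$.
By Kummer theory,
\[
\Gal(F_2/K_n)\simeq\Hom(W,\Z/p^n),
\]
and the Frobenius of $w\notin\Sigma$ corresponds to $\log_w$.
Formula \eqref{eq:lk}, with an arbitrary homomorphism in place of $\log_w$, defines a homomorphism $\Gal(F_2/K_n)\to\mathcal{Y}$.
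It sends the Frobenius of $w$ to the second component.

This homomorphism is surjective.
Indeed, given $(y,(b_i))\in\mathcal{Y}$, we may lift $y$ to an $R$-linear map $\Lambda\to E$ which sends each $w_i$ to a lift of $b_i$.
Its composite with $W\to\Lambda$ has values in $R$, so it is of the form $\beta\mapsto\sum_gf(g\beta)g^{-1}$ with $f\in\Hom(W,\Z_p)$.
Then $f\bmod p^n$ is a preimage.

Put $F_0=K_n(V_n^{1/p^n})$.
By the Chebotarev density theorem, it remains to show that
\begin{equation}\label{eq:disj}
F_2\cap F_0F_1=K_n,\qquad F_1\cap F_0=K .
\end{equation}
Complex conjugation acts by $+1$ on $\Gal(F_2/K_n)$, and by $-1$ on $\Gal(F_0/K_n)\subset\Hom(V_n,\mu_{p^n})$ and on $\mathcal{X}$.
This gives the first equality.
It acts trivially on $\Gal(K_n/K)$, so $F_1\cap K_n=K$.
If $k_0=\Q$, then $F_0=K_n$ and we are done.
In general, $\Gal(F_1\cap F_0/K)$ is a quotient of both $\mathcal{X}$ and $\Gal(F_0/K_n)$, and the absolute Galois group of $k_0$ acts on the latter by the cyclotomic character.
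If $F_1\cap F_0\neq K$, then $\mu_p$ is therefore a quotient of $\mathcal{X}$ as a Galois module over $k_0$.
This implies $\mu_p\subset K$, and in case (A) it also implies $\mu_p(K)^{\chi}\neq0$.
These contradict our hypotheses.
\end{proof}

The second equality of \eqref{eq:disj} is the only place where the hypotheses on roots of unity are used.

\section{Stickelberger elements and linking numbers}\label{sec:Stick}

\subsection{Review of the refined class number formula}

Let $F\subset F'$ be CM-fields which are abelian over a totally real field $k'$.
Let $S$ be a finite set of places of $k'$ containing the archimedean places and those ramified in $F'$.
Let $T$ be a finite set of primes, disjoint from $S$, with at least two residue characteristics.
We write $\theta_{F',S,T}=\sum_{\xi}L_{S,T}(0,\xi)e_{\xi^{-1}}\in\Z_p[\Gal(F'/k')]^-$ for the usual $S$-truncated and $T$-modified Stickelberger element.

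Suppose that $v_1,\dots,v_r\in S$ are finite primes which split completely in $F$, and fix primes $w_i$ of $F$ above them.
Put $S_0=S\setminus\{v_1,\dots,v_r\}$, and let $I$ be the kernel of $\Z_p[\Gal(F'/k')]^-\to\Z_p[\Gal(F/k')]^-$.
For $u\in F^{\times}\otimes\Z_p$ we put
\[
\Ord_i(u)=\sum_{g}\ord_{w_i}(gu)g^{-1},\qquad
\Rec_i(u)=\sum_g(\rec_{w_i}(gu)-1)g^{-1}\in I/I^2,
\]
where $g$ runs over $\Gal(F/k')$.

\begin{thm}[\cite{BBDS}, \cite{DKS}, together with \cite{Bur}, \cite{BKS}]\label{thm:MRS}
We have $\theta_{F',S,T}\in I^r$.
For any $u_1,\dots,u_r\in(\OO_{F,S,T}^{\times}\otimes\Z_p)^-$, we have
\[
\det(\Ord_l(u_i))\,\theta_{F',S,T}\equiv\theta_{F,S_0,T}\det(\Rec_l(u_i))\pmod{I^{r+1}}.
\]
\end{thm}

This is the minus $p$-part of a case of the conjecture of Mazur--Rubin and Sano.
That conjecture follows from eTNC by \cite[Theorem 5.16]{BKS} (see also \cite{Bur}), and its minus part is now known (see \cite[Theorem 1 and \S1.1]{DKS}).
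It is usually written as $\theta_{F',S,T}\equiv(\bigwedge_i\Rec_i)(\epsilon)$, where $\epsilon$ is the Rubin--Stark element of $F$ for $v_1,\dots,v_r$.
The above form follows, since the definition of $\epsilon$ gives
$\det(\Ord_l(u_i))\,\epsilon=\theta_{F,S_0,T}\,u_1\wedge\dots\wedge u_r$ on the minus part.

\subsection{Computation of the derivatives}

We return to $K/k'$ and $Q$ as in \S\ref{Intro1}.
We extend $\log_{w_i}$ by $\lambda_i\circ\rec_{w_i}$.
Let $a_{il}\in\Q_p[H]^-$ be a lift of the linking number $\lk(w_i,w_l)$ for the extension $K/k'$.

\begin{prop}\label{prop:der}
We have
\begin{gather*}
\partial(w_1)\approx a_{11},\qquad
\partial(w_1,w_2)\approx a_{12}a_{21},\\
\partial(w_1,w_2,w_3)\approx a_{12}a_{23}a_{31}+a_{13}a_{32}a_{21}.
\end{gather*}
\end{prop}

\begin{proof}
The group $\Gamma$ is generated by inertia groups at primes not above $p$.
Hence $K_Q$ and $K$ contain the same $p$-power roots of unity.
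Let $\psi$ be an odd character of $H$ and let $F\subset K$ be the field which it cuts out.
Let $F'$ be the composite of $F$ and the fields cut out by the $\lambda_i$, and let $S$ consist of the archimedean places and those ramified in $F'/k'$.
The $\psi$-component of $\theta_Q$ is that of the $S$-truncated Stickelberger element of $F'/k'$.
By Deligne--Ribet \cite{DR}, it becomes $p$-integral after multiplication by $q$.
So the $d_Q$ have bounded denominators and are well defined up to $\approx$.

We claim that $d_Q\approx z$, where $z$ is the coefficient of $t_1\cdots t_r$ in
\begin{equation}\label{eq:det}
\det\Bigl(a_{il}t_l+\delta_{il}\sum_{m\neq i}f_{im}t_m\Bigr)_{i,l}.
\end{equation}
Since $\Z_p[H]^-$ has finite index in the maximal order, it is enough to prove this after applying each $\psi$.

Fix a set $T$ of two primes of $k'$, unramified in $K$ and of different residue characteristics.
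We may assume that $n$ is large, so that $v_i\notin T$.
Fix a power $q'$ of $p$ which kills the $p$-parts of the multiplicative groups of the residue fields of $K$ above $T$.
We apply Theorem \ref{thm:MRS} to $u_i=N_{K/F}(\beta_{w_i})^{q'}$, for which $\Ord_l(u_i)=qq'\delta_{il}$.
Consider the ring homomorphism
\[
\Phi:\Z_p[\Gal(F/k')\times\Gamma]^-\to(\Z_p[\psi]/p^n)[t_1,\dots,t_r]/(t_1^2,\dots,t_r^2)
\]
which sends $(g,\gamma)$ to $\psi(g)\prod_m(1+\lambda_m(\gamma)t_m)$.
It kills $I^{r+1}$.
For $m\neq l$ we have $\lambda_m\circ\rec_{w_l}=f_{lm}\ord_{w_l}$.
Hence, up to $\approx$, the linear part of $\Phi(\Rec_l(u_i))$ is $qq'$ times the image under $\psi$ of the $(i,l)$ entry in \eqref{eq:det}.

Let $\Theta$ be the image under $\Phi$ of the integral element $q\psi(\theta_Q)$.
Put $\Delta=\Phi(\prod_{v\in T}(1-Nv\Frob_v^{-1}))$.
Its constant term is $\Delta_0=\prod_{v\in T}(1-Nv\,\psi(\Frob_v)^{-1})$, a fixed non-zero number.
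Theorem \ref{thm:MRS} gives
\[
(qq')^r\Delta\Theta\approx q(qq')^r\Delta_0\,\psi(\theta_{\emptyset})\psi(z)\,t_1\cdots t_r .
\]
As $(\Delta-\Delta_0)^{r+1}=0$, there is an element $\Delta'$ with constant term $\Delta_0^r$ such that $\Delta'\Delta=\Delta_0^{r+1}$.
We multiply by $\Delta'$ and compare the coefficients of $t_1\cdots t_r$.
That of $\Theta$ is $q\psi(\theta_{\emptyset}d_Q)$.
Cancelling fixed non-zero factors, we obtain the claim.

Expanding \eqref{eq:det}, we find $d_1\approx a_{11}$, $d_{12}\approx a_{11}a_{22}-a_{12}a_{21}+f_{12}f_{21}$, and
\begin{align*}
d_{123}\approx{}&\det(a_{il})+a_{11}f_{23}f_{32}+a_{22}f_{13}f_{31}+a_{33}f_{12}f_{21}\\
&+f_{12}f_{23}f_{31}+f_{13}f_{32}f_{21}.
\end{align*}
All terms have bounded denominators, so we may substitute these into Definition \ref{defn:der}.
This gives the proposition.
\end{proof}

\subsection{Proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

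\begin{proof}[Proof of Theorem \ref{thm1}]
The assumption on $w_0$ gives $x_{w_0}=0$.
It also gives $y_{w_0}=0$, because $K_n(\beta_D^{1/q})/K_n$ is unramified outside $p$ for every $D$.
By \eqref{eq:polar}, all the linking numbers among $w_0$, $w_i$ and $w'_l$ are integral, except possibly $\lk(w_i,w'_l)$.
Put
\[
\tilde x_i=\lk(w_0,w_i)\,x_{w_i}\in X,\qquad \tilde y_l=\lk(w'_l,w_0)\,y_{w'_l}\in X^* .
\]
For large $n$, Proposition \ref{prop:der} gives
\[
\partial(w_0,w_i,w'_l)\equiv\tilde y_l(\tilde x_i)\pmod R .
\]
Thus $M$ is the image of $\sum_iR\tilde x_i$ under $(\tilde y_l)_l:X\to(E/R)^s$.
This proves the first assertion.

By Proposition \ref{prop:cheb}, whatever the preceding primes are, $(\lk(w_0,w_i),x_{w_i})$ is equidistributed in $R/q_n\times X$.
Likewise, under the condition $x_{w'_l}=0$, the pair $(\lk(w'_l,w_0),y_{w'_l})$ is equidistributed in $R/q_n\times X^*$.
As $R$ is local, each $\tilde x_i$ and each $\tilde y_l$ takes any given value with density at least $(1-1/p)/\#X$.
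So, with density tending to $1$, the $\tilde x_i$ exhaust $X$ and the $\tilde y_l$ exhaust $X^*$.
In that case $M\simeq X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Proposition \ref{prop:der} and \eqref{eq:polar}, we have $a\,\partial(w)\equiv y_w(ax_w)\pmod R$.
By Proposition \ref{prop:cheb}, $(x_w,y_w)$ is equidistributed in $X\times X^*$.
The map $y\mapsto\tau\circ y$ identifies $X^*$ with the character group of $X$.
Both assertions now follow from the orthogonality of characters.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By Proposition \ref{prop:cheb} and induction on $r$, the family $A=(\lk(w_i,w_l))_{i\neq l}$ is distributed as a random $X$-matrix modulo $q_n$.
In case (B), formula \eqref{eq:lk} shows that the linking number of $g_iw_i$ and $g_lw_l$ for $K/K^H$ is $\pr_H(g_i\lk(w_i,w_l)g_l^{-1})$.
So in both cases Proposition \ref{prop:der} gives $\partial[\mathbf{w}]\approx\cyc(A)$.
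A compact open set is stable under sufficiently small translations, and the theorem follows.
\end{proof}

\section{Recovering a module from cyclic sums}\label{sec:alg}

In this section we prove Theorem \ref{thm4}.
What remains is a purely algebraic problem.

\subsection{Cyclic sums over a field}

Let $\mathcal{V}$ be a set partitioned into at least four non-empty parts.
By an edge, a triangle or a tetrahedron, we mean two, three or four elements lying in distinct parts.
Let $\alpha=(\alpha_{uv})$ be a family of elements of a field $F$, indexed by the ordered edges.
We say that $\alpha$ is {\it generic} if no $\alpha_{uv}$ is zero and the following holds.
Put
\[
\rho(uvw)=\frac{\alpha_{uv}\alpha_{vw}\alpha_{wu}}{\alpha_{vu}\alpha_{wv}\alpha_{uw}} .
\]
Then, for every tetrahedron with vertices labelled $1,2,3,4$, no product of one, two or three of
\begin{equation}\label{eq:faces}
\rho(123),\quad\rho(134),\quad\rho(142),\quad\rho(243)
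\end{equation}
equals $1$.
Note that the product of all four is always $1$.

\begin{lem}\label{lem:tri}
Let $\alpha$ be generic.
Suppose that a family $\beta$ has the same values of $\alpha_{uv}\alpha_{vu}$ and of $\alpha_{uv}\alpha_{vw}\alpha_{wu}+\alpha_{vu}\alpha_{wv}\alpha_{uw}$ as $\alpha$ does, on all edges and triangles.
Then there are $z_u\in F^{\times}$ such that either $\beta_{uv}=z_u\alpha_{uv}z_v^{-1}$ for all edges, or $\beta_{uv}=z_u\alpha_{vu}z_v^{-1}$ for all edges.
\end{lem}

\begin{proof}
Put $c_{uv}=\beta_{uv}/\alpha_{uv}$, so that $c_{uv}c_{vu}=1$.
On a triangle, the two cyclic products of $\beta$ have the same sum and the same product as those of $\alpha$.
Hence $c_{uv}c_{vw}c_{wu}$ is either $1$ or $\rho(uvw)^{-1}$.
We call the triangle direct or reversed accordingly.

The product of $c_{uv}c_{vw}c_{wu}$ over the four faces in \eqref{eq:faces} is $1$.
By genericity, the faces of a tetrahedron are therefore all direct or all reversed.
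Since there are at least four parts, any two triangles are joined by a chain of tetrahedra.
After transposing $\alpha$ if necessary, we may thus assume that every triangle is direct.

Fix a vertex $o$, and put $z_v=c_{vo}$ for $v$ outside the part of $o$.
Then $c_{uv}=z_uz_v^{-1}$ for all edges outside that part.
For $u$ in the part of $o$, the element $c_{uv}z_v$ takes the same value at both ends $v$ of any such edge.
So it is independent of $v$, and we take it as $z_u$.
\end{proof}

\subsection{Cyclic sums over $E$}

In case (A) we put $Z=E$ and $O=R$.
In case (B) we put $Z=\Q_p$ and $O=\Z_p$.
In both cases $Z$ is central in $E$, and $O=Z\cap R$ is a local ring.

Let $A=(a_{il})_{i\neq l}$ be a family in $E$ of size at least $4$.
In case (A), we call $A$ generic if its image in each field factor of $E$ is generic, the parts being singletons.
In case (B), we write $\pr=\pr_{\langle j\rangle}:E\to\Q_p$ and put
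\[
\alpha_{(i,g),(l,g')}=\pr(ga_{il}g'^{-1}),
\]
the parts being the sets $\{i\}\times G$.
We call $A$ generic if $\alpha$ is generic and if, for each $H=\langle j,h\rangle$, no non-trivial automorphism of the $\Q_p$-algebra $\Q_p[H]^-$ fixes $\pr_H(a_{12})\pr_H(a_{21})$.

\begin{prop}\label{prop:gauge}
Suppose that $A$ is generic and that $\cyc(B)=\cyc(A)$.
Then there are an idempotent $e\in Z$ and elements $z_i\in Z^{\times}$ such that
\begin{equation}\label{eq:gauge}
b_{il}=z_iz_l^{-1}\bigl(ea_{il}+(1-e)a_{li}\bigr)\qquad(i\neq l).
\end{equation}
In case (B), we have $e=1$ unless $G$ is an abelian $2$-group.
\end{prop}

\begin{proof}
In case (A), apply Lemma \ref{lem:tri} to each field factor of $E$.

In case (B), define $\beta$ from $B$ in the same way as $\alpha$ from $A$.
Lemma \ref{lem:tri} provides $z_{(i,g)}\in\Q_p^{\times}$.
Both $\alpha$ and $\beta$ are unchanged when $g$ and $g'$ are multiplied on the left by the same $h\in G$.
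Hence $\eta(h)=z_{(i,hg)}/z_{(i,g)}$ is independent of $(i,g)$, and $\eta$ is a character of $G$.
Both families change sign when only $g$ is multiplied by $j$, so $\eta(j)=1$.
Put $z_i=z_{(i,1)}$.
Comparing the coefficients of $g^{-1}$, we see that the two alternatives of the lemma read
\begin{align*}
b_{il}&=z_iz_l^{-1}\iota(a_{il}),&&\text{where }\iota(g)=\eta(g)^{-1}g,\\
b_{il}&=z_iz_l^{-1}\iota(a_{li}),&&\text{where }\iota(g)=\eta(g)g^{-1}.
\end{align*}
In either alternative, the linear map $\iota$ commutes with $\pr_H$ and induces an automorphism of $\Q_p[H]^-$.
By $\cyc(B)=\cyc(A)$, it fixes $\pr_H(a_{12})\pr_H(a_{21})$.
So it is the identity on each $\Q_p[H]^-$, and hence on $E$.

The first alternative now gives \eqref{eq:gauge} with $e=1$, and the second gives it with $e=0$.
In the second, $\iota$ is an anti-automorphism, so $G$ is abelian.
Moreover $g^2=\eta(g)$ in $E$, which implies $g^2\in\langle j\rangle$ for all $g$.
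\end{proof}

\subsection{Integrality}

In \eqref{eq:gauge}, the idempotent $e$ need not lie in $R$ and the $z_i$ need not be units of $R$.
The next proposition overcomes this difficulty.

\begin{prop}\label{prop:main}
Let $M$ be a finite $R$-module and $h_0$ a positive integer.
Then there is an $M$-matrix $A$ with the following property.
If $M'$ is an $R$-module of order at most $h_0$ and $\cyc(A)=\cyc(B)$ for some $M'$-matrix $B$, then $M$ is isomorphic to a subquotient of $M'$ or, in case (A) only, of $M'^{\vee}$.
\end{prop}

\begin{proof}
{\it Step 1: a random choice of $A$.}
Let $N$ be a large integer.
We use one index $0$, and $2\#M$ blocks of $N$ indices each.
The blocks are labelled by the elements of $M\sqcup M^*$.
We put $(x_0,y_0)=(0,0)$.
We put $(x_i,y_i)=(x,0)$ if $i$ is in the block of $x\in M$, and $(x_i,y_i)=(0,y)$ if $i$ is in the block of $y\in M^*$.

Let $\varpi=1$ in case (A).
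In case (B), let $\varpi\in R$ be the sum of a set of representatives of $G/\langle j\rangle$, so that $\pr(g\varpi g'^{-1})=\pm1$ for all $g,g'$.
We put $a_{0i}=a_{i0}=\varpi$.
We choose the other entries $a_{il}\in y_l(x_i)+R$ independently by the Haar measures.

Then $A$ is generic with probability one, as non-genericity is given by finitely many non-trivial polynomial equations.
To see this for \eqref{eq:faces}, label the tetrahedron so that the vertices $2,3,4$ do not belong to the index $0$.
Up to inversion, each product in question is a non-empty product of the first three terms.
These terms involve the independent ratios $\alpha_{23}/\alpha_{32}$, $\alpha_{34}/\alpha_{43}$ and $\alpha_{42}/\alpha_{24}$, respectively.

{\it Step 2: patterns.}
Fix a power $\kappa\geq h_0$ of $p$ such that $\kappa M=0$ and $\kappa e\in O$ for all idempotents $e$ of $Z$.
Suppose that $A$ is generic and that $M'$ and $B$ are as in the statement, with $b_{il}\equiv y'_l(x'_i)$.
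We apply Proposition \ref{prop:gauge} and normalize $z_0=1$.
Then $z_i\varpi=b_{i0}$ and $z_i^{-1}\varpi=b_{0i}$ lie in $\kappa^{-1}R$.
So $z_i$ belongs to
\[
\Omega=\{z\in Z^{\times}\mid z,z^{-1}\in\kappa^{-1}O\}.
\]
Fix a finite subset $\Omega_0\subset\Omega$ which represents $\Omega$ modulo $\kappa^5O$.
Replacing the $z_i$ by their representatives changes $z_iz_l^{-1}$ by an element of $\kappa^2O$, while $ea_{il}+(1-e)a_{li}\in\kappa^{-2}R$.
After this replacement, we therefore still have
\begin{equation}\label{eq:fit}
y'_l(x'_i)\equiv z_iz_l^{-1}\bigl(ea_{il}+(1-e)a_{li}\bigr)\pmod R
\end{equation}
for all distinct non-zero indices $i,l$.

By a {\it pattern} we mean a collection $(M',e,(x_i',y_i',z_i)_{i\neq0})$ with $z_i\in\Omega_0$.
Here $M'$ is taken from a finite set of representatives of the modules of order at most $h_0$.
We say that $A$ {\it fits} the pattern if \eqref{eq:fit} holds.
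There are at most $C^N$ patterns, where $C$ is independent of $N$.

{\it Step 3: counting.}
Given a pattern and a pair $\{i,l\}$ of distinct non-zero indices, put $t=z_iz_l^{-1}$.
We call the pair {\it bad} if the homomorphism
\[
R^2\to(E/R)^2,\qquad(a,b)\mapsto\bigl(t(ea+(1-e)b),\ t^{-1}(eb+(1-e)a)\bigr)
\]
is non-zero.
For a bad pair, the two congruences \eqref{eq:fit} for $(i,l)$ and $(l,i)$ hold together with probability at most $1/p$.
Different pairs give independent events.
So the probability that $A$ fits some pattern with at least $N^2$ bad pairs is at most $C^Np^{-N^2}$.
This is less than $1$ for large $N$.
We fix such an $N$ and a generic $A$ which fits no such pattern.

{\it Step 4: conclusion.}
Let $M'$ and $B$ be as in the statement.
By Steps 2 and 3, $A$ fits a pattern with module $M'$ and fewer than $N^2$ bad pairs.
Choose one index from each block uniformly at random.
A given pair is chosen with probability at most $N^{-2}$, so some choice contains no bad pair.
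We fix such a choice.

For any two chosen indices, the elements $t^{\pm1}e$ and $t^{\pm1}(1-e)$ lie in $Z\cap R=O$.
Hence $t\in O^{\times}$ and $e\in O$.
As $O$ is local, $e$ is $0$ or $1$.
After a common rescaling, we may assume that $z_i\in O^{\times}$ for all chosen $i$.

Let $i$ run over the indices chosen from the blocks labelled by $M$, and $l$ over those from the blocks labelled by $M^*$.
The rows of $(y_l(x_i))_{i,l}$ generate a module isomorphic to $M$.
If $e=1$, then by \eqref{eq:fit} this matrix equals $(y'_l(x'_i))_{i,l}$ up to multiplying rows and columns by central units.
The rows of the latter generate a subquotient of $M'$, as desired.
If $e=0$, then $R$ is commutative and we get $(y'_i(x'_l))_{i,l}$ instead.
Its rows generate a subquotient of $M'^*\simeq M'^{\vee}$.
In case (B) this happens only when $G$ is an abelian $2$-group.
Then $R$ is a product of discrete valuation rings, and $M'^{\vee}\simeq M'$.
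\end{proof}

\subsection{Proof of Theorem \ref{thm4}}

\begin{proof}[Proof of Theorem \ref{thm4}]
By Theorem \ref{thm3}, condition (i) says that $\nu_r(M)=\nu_r(X)$ for all $r$.
In case (A), the transpose of a random $X$-matrix is a random $X^*$-matrix, and transposition does not change $\cyc$.
Hence (ii) implies (i) in both cases.

Conversely, assume (i).
The support of $\nu_r(M)$ is the set of $\cyc(A)$ for all $M$-matrices $A$ of size $r$, and similarly for $X$.
So we may apply Proposition \ref{prop:main} in both directions, with $h_0=\max(\#M,\#X)$.
It shows that each of $M$ and $X$ is isomorphic to a subquotient of the other or, in case (A), of the dual of the other.
In particular $\#M=\#X$.
The subquotients are then the whole modules, and (ii) follows.
\end{proof}

\begin{rem}\label{rem:finite}
The structure can be certified by finitely many $L$-values.
Consider case (B), where $h_0=\#X$ is given by the analytic class number formula.
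For a module $M$ of order $h_0$, take $A$ as in Proposition \ref{prop:main}, say of size $r$.
Then $\cyc(A)$ lies outside the supports of the $\nu_r(M')$ for the finitely many $M'\not\simeq M$ of order $h_0$.
Choose a compact open neighbourhood $U_M$ of $\cyc(A)$ which is disjoint from these compact sets.
It depends only on $R$ and $M$.
Let $n$ be large.
By the proof of Theorem \ref{thm3}, we have $X\simeq M$ if and only if $\partial[\mathbf{w}]\in U_M$ for a single tuple $\mathbf{w}\in\PP_n^r$, and such tuples then have positive density.
\end{rem}

\end{document}
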